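\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[textwidth=145mm,textheight=215mm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Pe}{\mathcal{P}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Rm}{\mathcal{R}}
\newcommand{\dw}{\dot w}
\newcommand{\Scal}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title{Convergence result for a non monotone scheme for anisotropic mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the scheme of Bonnetier, Bretin and Chambolle for anisotropic motion by mean curvature in $\R^d$, which alternates thresholding and convolution with
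\[
K_{\phi,h}=\F^{-1}\left[e^{-4\pi^2h\,\phi^o(\xi)^2}\right].
\]
This kernel changes sign in general. Its authors proved that the scheme is consistent and left its convergence open. We prove that it converges to the generalized (level set) flow, in every dimension, for all times and from any closed set, whenever the norm $\phi^o$ is smooth away from the origin. The missing comparison principle is replaced by a weighted energy estimate, which relies on the convexity of $\phi^o$ and on a positivity property of characteristic functions along lines.
\end{abstract}

\section{Introduction and motivation}

Threshold dynamics is a simple and fast way to compute interfaces that move by curvature, as grain boundaries and crystal surfaces do. Its convergence past singularities is usually derived from the fact that it preserves inclusions. In the anisotropic case this property is often unavailable.

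\subsection{Motion by isotropic mean curvature}

One step of the Bence-Merriman-Osher algorithm \cite{MBO} convolves the characteristic function $\chi_E$ of a set with the heat kernel at time $h$, and keeps the points where the result is at least $1/2$. Evans \cite{Ev} and Barles and Georgelin \cite{BG} proved that the iterates converge to the generalized mean curvature flow of \cite{ES,CGG}. Both proofs use the positivity of the heat kernel.

Two other approaches do not rely on comparison. Esedo\u glu and Otto \cite{EO} showed that the algorithm is a minimizing movement for a nonlocal perimeter. From there, Laux and Otto \cite{LO1,LO2} proved convergence to weak solutions, under the assumption that the energies converge. Swartz and Yip \cite{SY} proved convergence with a rate, as long as a classical solution exists.

\subsection{Motion by anisotropic mean curvature}

Throughout the paper, $d\ge2$ and the surface tension satisfies
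\begin{equation}\label{hyp}
\phi^o \text{ is a norm on }\R^d,\qquad \phi^o\in C^\infty(\R^d\setminus\{0\}).
\end{equation}
Strict convexity is not required. The level set equation of motion by $\phi$-curvature is
\begin{equation}\label{HJ}
u_t=F(\nabla^2u,\nabla u),\qquad F(X,p)=\phi^o(p)\,\phi^o_{\xi\xi}(p):X .
\end{equation}
A bounded uniformly continuous datum, $g\in BUC(\R^d)$, gives rise to a unique viscosity solution $u$. The sets $\{u(\cdot,t)\ge0\}$ form the generalized flow from $\{g\ge0\}$.

Chambolle and Novaga \cite{CN} obtained a convergent algorithm by solving a nonlinear heat equation at each step. For linear convolutions, Ishii, Pires and Souganidis \cite{IPS} proved convergence for a large class of nonnegative kernels, and Fuchs and Laux \cite{FL} proved convergence of the energies for such kernels and mean convex data. However, Elsey and Esedo\u glu \cite{EE} showed that a nonnegative kernel can only produce a surface tension whose Wulff shape is a zonoid; see also \cite{EJZ}. When $d\ge3$ this excludes many smooth anisotropies, for instance all those with a Wulff shape close to an octahedron. For kernels that change sign, energy dissipation and $\Gamma$-convergence of the energies are studied in \cite{EE,EJ}. These results do not identify the limiting motion.

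\subsection{The non monotone algorithm and its convergence}

Let $\F f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}dx$. Bonnetier, Bretin and Chambolle \cite{BBC} introduced the scheme
\begin{equation}\label{Th}
T_hE=\left\{x\in\R^d\ ;\ K_{\phi,h}*\chi_E(x)\ge\tfrac12\right\},\qquad
K_{\phi,h}=\F^{-1}\left[e^{-4\pi^2h\,\phi^o(\xi)^2}\right],
\end{equation}
which is explicit for every anisotropy and in every dimension. Their main result is that one step, applied to the level sets of a smooth function, is consistent with \eqref{HJ}. They left open whether the iterates converge. To our knowledge, this has remained open even for smooth flows. We prove the following.

\begin{theorem}\label{main}
Assume \eqref{hyp}. Let $g\in BUC(\R^d)$ and let $u$ be the viscosity solution of \eqref{HJ} with $u(\cdot,0)=g$. For all $T,\delta>0$ there exists $h_0>0$ such that, for all $0<h\le h_0$, all integers $0\le k\le T/h$, all $c\in\R$ and all measurable sets $E$,
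\begin{align}
E\subset\{g\ge c\}\quad&\Longrightarrow\quad T_h^kE\subset\{u(\cdot,kh)>c-\delta\},\label{outer}\\
E\supset\{g>c\}\quad&\Longrightarrow\quad T_h^kE\supset\{u(\cdot,kh)\ge c+\delta\}.\label{inner}
\end{align}
\end{theorem}

The set $E$ may be unbounded, have infinite perimeter, and depend on $h$. Nothing is assumed on the energies or on the singularities of the flow. Since $u$ is uniformly continuous on $\R^d\times[0,T]$, the usual convergence statements follow at once.

\begin{corollary}\label{cor}
Let $E=\{g\ge0\}$ and $E_h(t)=T_h^{[t/h]}E$.
\begin{itemize}
\item[(i)] As $h\to0$, $\chi_{E_h(t)}(x)$ tends to $1$ locally uniformly in $\{u>0\}$, and to $0$ locally uniformly in $\{u<0\}$. In particular, $E_h(t)\to\{u(\cdot,t)\ge0\}$ in $L^1_{loc}$ whenever $\{u(\cdot,t)=0\}$ has measure zero.
\item[(ii)] The functions $u_h(x,t)=\sup\{c\ ;\ x\in T_h^{[t/h]}\{g\ge c\}\}$ converge to $u$ uniformly on $\R^d\times[0,T]$, for every $T$.
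\end{itemize}
\end{corollary}

The proof follows the evolution of the energy of \cite{EO}, multiplied by a weight that grows exponentially across a smooth barrier. Weighted areas were used in this way by Brakke \cite{Br} and Ilmanen \cite{Il2} to prove avoidance principles for varifold flows. Localized energies and inner variations were applied to thresholding by Laux and Otto \cite{LO1,LO2}. The Cahn-Hoffman field of a smooth flow serves as a test field in the weak-strong uniqueness proof of Laux, Stinson and Ullrich \cite{LSU}. What has to be added is a sign for the normal component of the discrete stress, valid for \emph{every} set. It plays the part of the nonpositivity of the discrepancy in Ilmanen's analysis of the Allen-Cahn equation \cite{Il1}.

In section 2, we establish the required properties of the kernel, among them this sign (Propositions \ref{lines} and \ref{symbol}). In section 3, we derive an asymptotic maximum principle for the scheme and deduce Theorem \ref{main}.

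\section{Properties of the anisotropic kernel $K_\phi$ and of its symbol}

We abbreviate
\[
\sigma=\phi^o,\qquad \e=\sqrt h\le1,\qquad m(\xi)=e^{-\sigma(\xi)^2},\qquad K_h=K_{\phi,h},\qquad K_\phi=K_{\phi,1}.
\]
For a bounded symbol $a$, we set $a(\e D)f=\F^{-1}[a(2\pi\e\xi)\F f]$ and denote by $\check a$ the convolution kernel of this operator. Thus $K_h=\check m$, and $\partial_jK_h$ corresponds to the symbol $i\e^{-1}\xi_jm$. We write $\Scal ff'=\int ff'$ and $\|\cdot\|$ for the $L^2$ norm. Let
\[
\mu_0=m^{1/2},\quad \mu_1=(1-m)^{1/2},\qquad
\D(f)=\|\mu_0(\e D)f\|^2,\quad \Pe(f)=\|\mu_1(\e D)f\|^2 .
\]
Then $\|f\|^2=\D(f)+\Pe(f)$. Up to a factor, $\Pe(\chi_E)$ is the nonlocal perimeter of \cite{EO}. Since $1-m$ is comparable to $\min(1,|\xi|^2)$, Plancherel's theorem gives
\begin{equation}\label{transl}
\|f(\cdot+\e z)-f\|^2\le C(1+|z|)^2\,\Pe(f),\qquad z\in\R^d .
\end{equation}

We first need the endpoint case of the decay estimate of \cite{BBC}.

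\begin{prop}[Decay of $K_\phi$]\label{decay}
For $j=0,1$, we have $|\nabla^jK_\phi(x)|\le C(1+|x|)^{-d-2-j}$. Consequently $\|K_h\|_{L^1}\le C$, $\|\nabla K_h\|_{L^1}\le C/\e$, $|K_h|\le C\e^{-d}$, and for every $r>0$,
\begin{equation}\label{tail}
\int_{|z|>r}\big(|K_h|+|\nabla K_h|\big)\,dz\le C_r\,h .
\end{equation}
\end{prop}

\begin{proof}
Boundedness is clear, so let $|x|\ge1$. It suffices to estimate the inverse Fourier transform of $a=\xi^\nu(m-e^{-|\xi|^2})$ for $|\nu|=j$. By homogeneity of $\sigma$ near $0$ and Gaussian decay at infinity, $|\nabla^la(\xi)|\le C_l|\xi|^{2+j-l}$ for all $l\ge0$ and $\xi\ne0$. Split $a$ with a smooth cutoff at $|\xi|\sim1/|x|$. The inner part has $L^1$ norm at most $C|x|^{-d-2-j}$. In the outer part we integrate by parts $l>d+2+j$ times, which gives the bound
\[
C|x|^{-l}\int_{|\xi|>1/|x|}|\xi|^{2+j-l}d\xi= C'|x|^{-d-2-j}.
\]
The remaining statements follow from $K_h=\e^{-d}K_\phi(\cdot/\e)$.
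\end{proof}

The function
\[
L(\tau)=1-(1+2\tau^2)e^{-\tau^2}
\]
is negative for small $\tau\neq0$. Its quadratic form is nevertheless nonnegative on characteristic functions. The reason is the triangle inequality, which also underlies the approximate monotonicity of the energies in \cite{EO}. We need a weighted version.

\begin{prop}[Positivity along lines]\label{lines}
Let $\chi$ be the characteristic function of a bounded measurable set, let $\gamma$ be a bounded continuous real function, and let $W=\gamma\chi$. For $n\in\R^d$,
\[
\Scal{W}{L(\e n\cdot D)W}\ge-C\big(I\,\Pe(W)^{1/2}+I^2\big),
\]
where $C$ depends only on $\sigma$ and on a bound for $|n|$, and
\[
I^2=\int_\R e^{-t^2/5}\,\big\|\big(\gamma(\cdot+\e tn)-\gamma\big)\chi\big\|^2dt .
\]
\end{prop}

\begin{proof}
Let $G(t)=(4\pi)^{-1/2}e^{-t^2/4}$ and $\rho(t)=tG(t)=-2G'(t)$. With $c(t)=1-\cos t\tau$,
\[
\int_0^\infty\!\!\int_0^\infty\rho(s+t)\big[c(s)+c(t)-c(s+t)\big]ds\,dt
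=\int_0^\infty(4-t^2)G(t)c(t)\,dt=L(\tau).
\]
The bracket is the real part of $(1-e^{is\tau})(1-e^{it\tau})$. Setting $\Delta_t=W-W(\cdot+\e tn)$, we obtain from Plancherel's theorem
\begin{equation}\label{repr}
\Scal{W}{L(\e n\cdot D)W}=\int_0^\infty\!\!\int_0^\infty\rho(s+t)\,\Scal{\Delta_t}{\Delta_{-s}}\,ds\,dt .
\end{equation}
Let $B_t=\big(\gamma-\gamma(\cdot+\e tn)\big)\chi(\cdot+\e tn)$, so that $\Delta_t-B_t=\gamma\,\big(\chi-\chi(\cdot+\e tn)\big)$. As $\chi$ only takes the values $0$ and $1$, we have $(\Delta_t-B_t)(\Delta_{-s}-B_{-s})\ge0$ pointwise. Hence
\[
\Scal{\Delta_t}{\Delta_{-s}}\ge-\|B_t\|\,\|\Delta_{-s}\|-\|B_{-s}\|\,\|\Delta_t\|-\|B_t\|\,\|B_{-s}\|.
\]
Now $\|B_t\|=\|(\gamma(\cdot-\e tn)-\gamma)\chi\|$, the norm $\|\Delta_t\|$ is bounded by \eqref{transl}, and $0\le\rho(s+t)\le Ce^{-(s^2+t^2)/5}$. The claim follows from \eqref{repr} and the Cauchy-Schwarz inequality.
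\end{proof}

Convexity allows us to compare the symbol $m$ with the one dimensional Gaussian in the direction of a Cahn-Hoffman vector.

\begin{prop}[Comparison of symbols]\label{symbol}
For $p,\xi\ne0$, let
\[
n=\nabla\sigma(p),\qquad s=\sigma(\xi)^2,\qquad
\alpha=\frac{n\cdot\xi}{\sigma(\xi)},\qquad \beta=\frac{p\cdot\nabla\sigma(\xi)}{\sigma(p)} .
\]
Then $|\alpha|,|\beta|\le1$. If $\beta=\pm1$, then $\nabla\sigma(\xi)=\pm n$ and $\alpha=\pm1$. Moreover,
\begin{equation}\label{H}
H:=1-m(\xi)-(1+\alpha^2)\,s\,m(\xi)\ \ge\ L(n\cdot\xi).
\end{equation}
\end{prop}

\begin{proof}
Since $\sigma$ is a norm, $|\nabla\sigma(p)\cdot\xi|\le\sigma(\xi)$ for all $p\neq0$ and all $\xi$. This gives the bounds on $\alpha$ and $\beta$. If $\beta=\pm1$, the nonnegative function $z\mapsto\sigma(z)\mp\nabla\sigma(\xi)\cdot z$ vanishes at $p$, and so does its gradient. Thus $\nabla\sigma(\xi)=\pm n$, and $\alpha=\pm1$ by Euler's identity. Finally,
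\[
e^{s}\big(H-L(n\cdot\xi)\big)=(1+2\alpha^2s)e^{(1-\alpha^2)s}-1-(1+\alpha^2)s\ \ge\ 2\alpha^2(1-\alpha^2)s^2\ \ge\ 0,
\]
where we used $e^x\ge1+x$.
\end{proof}

We end this section with a bound for operators with variable coefficients. Fix a bounded set $U$. Consider real functions $f,f'\in L^2$ that vanish outside $U$, a smooth amplitude $b(x,y)$, and a symbol $a$ which is the sum of a constant and a bounded integrable function. We set
\[
[b,a](f,f')=\iint f(x)\,b(x,y)\,\check a(x-y)\,f'(y)\,dx\,dy ,
\]
where the constant part of $a$ contributes a Dirac mass to $\check a$. A function of one variable is identified with the amplitude $b(x,y)=b(x)$. We write $b^T(x,y)=b(y,x)$ and $\bar b(x)=b(x,x)$. If the integrable part of $a$ belongs to $W^{1,1}\cap W^{1,\infty}$, then
\begin{equation}\label{ibp}
[(x_j-y_j)b,a]=i\e\,[b,\partial_ja].
\end{equation}
Also, $[b,a](f,f')=\pm[b^T,a](f',f)$, according as $a$ is even or odd.

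\begin{prop}[Variable coefficients]\label{ampl}
Let $\mu,\mu'\in\{1,\mu_0,\mu_1\}$, and set $\|f\|_\mu=\|\mu(\e D)f\|+\e\|f\|$. If $|a|\le\mu\mu'$, then
\[
|[b,a](f,f')|\le C\,\|b\|_{C^{2d+3}}\,\|f\|_\mu\,\|f'\|_{\mu'},
\]
where $C$ depends only on $\sigma$ and $U$.
\end{prop}

\begin{proof}
After multiplying $b$ by a fixed cutoff equal to $1$ on $U\times U$, we can write
\begin{gather*}
b(x,y)=\iint\hat b(\xi',\xi'')e^{i\xi'\cdot x+i\xi''\cdot y}d\xi'd\xi'',\\
\iint(1+|\xi'|)(1+|\xi''|)\,|\hat b|\,d\xi'd\xi''\le C\|b\|_{C^{2d+3}}.
\end{gather*}
By Plancherel's theorem, the contribution of one exponential is at most
\[
\|\mu(\e D)(e^{-i\xi'\cdot x}f)\|\ \|\mu'(\e D)(e^{i\xi''\cdot x}f')\|.
\]
Multiplication by $e^{-i\xi'\cdot x}$ shifts the argument of $\mu$ by $\e\xi'$. The functions $1,\mu_0,\mu_1$ are Lipschitz, so the first factor is at most $\|\mu(\e D)f\|+C\e|\xi'|\,\|f\|$. The second is treated in the same way.
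\end{proof}

As $\sigma^2$ has bounded second derivatives, the symbols we shall meet satisfy
\begin{equation}\label{symb}
\begin{aligned}
|m|+|\partial_i\partial_jm|+|\partial_i(\xi_jm)|&\le C\mu_0, &\qquad |\partial_jm|+|\xi_jm|&\le C\mu_0\mu_1,\\
|\partial_l(\xi_j\partial_im)|&\le C\mu_1, & |\xi_j\partial_im|&\le C\mu_1^2 .
\end{aligned}
\end{equation}

\section{The Bence-Merriman-Osher-like algorithm}

We use the following facts on viscosity solutions of \eqref{HJ}; see \cite{CGG,GGIS,BSS,Giga}.
\begin{itemize}
\item[$(V_1)$] For $g\in BUC(\R^d)$, the solution $u$ belongs to $BUC(\R^d\times[0,T])$ for every $T$. Locally uniform limits of solutions are solutions. If $u$ is a solution, so is $\Theta(u)$ for every continuous nondecreasing $\Theta$, and so is $-u$, since $\sigma$ is even.
\item[$(V_2)$] If $v$ is a bounded upper semicontinuous subsolution on $\R^d\times[0,T)$, $u$ is a bounded uniformly continuous solution, and $v(\cdot,0)\le u(\cdot,0)$, then $v\le u$.
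\item[$(V_3)$] A bounded upper semicontinuous function $v$ is a subsolution if, whenever $\varphi$ is smooth and $v-\varphi$ has a local maximum at a point with $t>0$, the following holds at that point: $\varphi_t\le F(\nabla^2\varphi,\nabla\varphi)$ if $\nabla\varphi\ne0$, and $\varphi_t\le0$ if $\nabla\varphi=0$ and $\nabla^2\varphi=0$.
\end{itemize}
The reduction $(V_3)$ is due to Barles and Georgelin \cite{BG}; see \cite[Section 2.2]{Giga} for general geometric equations.

We call \emph{discrete flow} with time step $h$ any sequence of measurable sets $(E_k)$ such that
\[
\{K_h*\chi_{E_k}>\tfrac12\}\subset E_{k+1}\subset\{K_h*\chi_{E_k}\ge\tfrac12\}.
\]
The iterates of $T_h$ form a discrete flow. Since $\int K_h=1$, the complements of the sets of a discrete flow form one too.

\subsection{An asymptotic maximum principle}

\begin{prop}\label{mp}
Let $U\subset\R^d$ be bounded and open, and let $\psi\in C^\infty(\R^d\times\R)$ satisfy
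\[
\nabla\psi\ne0\quad\text{and}\quad\psi_t<F(\nabla^2\psi,\nabla\psi)\qquad\text{on }\overline U\times[t_0,t_1].
\]
For every $\delta>0$ there exists $h_0>0$ with the following property. Let $h\le h_0$, and let $(E_k)_{k_0\le k\le k_1}$ be a discrete flow with $t_0\le k_0h\le k_1h\le t_1$. Assume that
\begin{equation}\label{bdry}
\psi(x,kh)\le0\quad\text{for }x\in E_k\cap U,\text{ whenever }k=k_0\text{ or }\dist(x,\partial U)\le\delta .
\end{equation}
Then $\psi(x,kh)\le\delta$ for all $k_0\le k\le k_1$ and all $x\in E_k\cap U$.
\end{prop}

\begin{proof}
Constants depend only on $\sigma,\psi,U,t_0,t_1,\delta$, and $h$ is small in terms of these data.

\medskip\noindent
1. \emph{The weighted energy.} We may assume that $\psi$ has compact support. Let $S=\sigma(\nabla\psi)$ and $n=\nabla\sigma(\nabla\psi)$, so that $F(\nabla^2\psi,\nabla\psi)=S\dive n$. Choose a bounded open set $V\supset\overline U$ and $c_0>0$ such that
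\begin{equation}\label{strict}
\nabla\psi\neq0,\qquad\psi_t-S\dive n\le-2c_0\qquad\text{on }\overline V\times[t_0,t_1].
\end{equation}
Set
\[
N=(d+4)/\delta,\qquad\lambda=N\log(1/\e),
\]
and fix $0<r\le\delta/2$ with $Nr\|\nabla\psi\|_{L^\infty}\le1/20$. Let $\eta\in C_c^\infty(B(0,r))$ be even and equal to $1$ on $B(0,r/2)$. We define
\begin{gather*}
\tilde K=\eta K_h,\qquad\chi_k=\chi_{E_k\cap U},\qquad\omega_k=e^{\lambda\psi(\cdot,kh)},\\
\En_k=\int\omega_k^2\,\chi_k\,(1-\tilde K*\chi_k)\,dx .
\end{gather*}
In steps 2 to 8 we prove that
\begin{equation}\label{gronwall}
\En_{k+1}\le\En_k+Ch(\En_k+\En_{k+1})+C .
\end{equation}

Fix $k$. From now on, $\psi$ and its derivatives are evaluated at time $kh$, and
\[
\omega=\omega_k,\quad\chi=\chi_k,\quad\chi'=\chi_{k+1},\qquad w=\omega\chi,\quad w'=\omega\chi',\quad\dw=w'-w .
\]
We call an amplitude \emph{tame} if its derivatives of each order $l\ge0$ are bounded by $C_l\e^{-1/10}$. By the choice of $r$, the amplitude
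\[
A(x,y)=\eta(x-y)\,\omega(x)/\omega(y)
\]
and its derivatives are bounded by $\e^{-1/20}$ times powers of $\lambda$. So $A$ is tame, and so are all the amplitudes below. Taylor's formula writes any tame $b$ as
\[
b=\bar b+\sum_j(x_j-y_j)b_j,\qquad b_j\text{ tame}.
\]
Note that $\En_k=\|w\|^2-[A,m](w,w)$.

\medskip\noindent
2. \emph{Coercivity.} If $\chi(x)\ne\chi(x+\e e_j)$, then $|w(x+\e e_j)-w(x)|\ge\omega(x)/2$. By \eqref{transl}, $\int\omega^2|\chi-\chi(\cdot+\e e_j)|\le C\Pe(w)$. On the other hand, a change of variables gives
\[
\sum_j\int\omega^2\,\partial_j\psi\,\big(\chi-\chi(\cdot+\e e_j)\big)=\e\int w^2\big(2\lambda|\nabla\psi|^2+O(1)\big)\ge\e\|w\|^2 .
\]
The same argument applies to $w'$. Hence, for $f\in\{w,w'\}$,
\begin{equation}\label{poinc}
\|f\|^2\le C\e^{-1}\Pe(f),\qquad\|f\|_{\mu_1}^2\le C\Pe(f).
\end{equation}
If $b$ is tame and $\bar b=0$, then \eqref{ibp}, \eqref{symb} and Proposition \ref{ampl} yield
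\begin{equation}\label{cmp}
|[b,m](f,f)|\le C\e^{9/10}\|f\|_{\mu_1}\|f\|\le C\e^{2/5}\Pe(f).
\end{equation}
With $b=A-1$, we find that $\En_k=(1+o(1))\Pe(w)$, and that
\[
\En':=\|w'\|^2-[A,m](w',w')=(1+o(1))\Pe(w').
\]
Since $\omega_{k+1}^2=\omega^2\big(1+2\lambda h\psi_t+O(\lambda^2h^2)\big)$,
\begin{equation}\label{time}
\En_{k+1}-\En'=2\lambda h\int\psi_t\,\omega^2\chi'(1-\tilde K*\chi')+O\big(\lambda^2h^2\|w'\|^2\big).
\end{equation}
By \eqref{poinc} this is $O(\lambda\e\Pe(w'))$. Therefore
\begin{equation}\label{equiv}
\En_k=(1+o(1))\Pe(w),\qquad\En_{k+1}=(1+o(1))\Pe(w').
\end{equation}

\medskip\noindent
3. \emph{Negligible terms.} Let
\[
\Rm=\D(\dw)+h\big(\Pe(w)+\Pe(w')\big).
\]
We write $\approx$ for equality up to $O(\lambda^{-2}\Rm)$. From \eqref{poinc} and
\begin{equation}\label{dw}
\|\dw\|^2=\D(\dw)+\Pe(\dw)\le\D(\dw)+2\Pe(w)+2\Pe(w'),
\end{equation}
we obtain
\begin{equation}\label{sizes}
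\|\dw\|_{\mu_0}+\e\|w'\|_{\mu_1}+\e^{3/2}\big(\|w'\|+\|\dw\|\big)\le C\Rm^{1/2}.
\end{equation}
In particular $\lambda^2h^2\|w'\|^2\approx0$. For tame $b$, we have the following rules.
\begin{itemize}
\item[$(R_1)$] $h[b,m](\dw,w')\approx0$. If $b$ vanishes to second order on the diagonal, then $[b,m](\dw,f)\approx0$ for $f\in\{w',\dw\}$.
\item[$(R_2)$] $\e[b,a](\dw,w')\approx\e[\bar b,a](\dw,w')$ for $a=\partial_jm$ and $a=\xi_jm$.
\item[$(R_3)$] $h[b,a](w',w')\approx h[\bar b,a](w',w')$ for $a=1$, $a=m$ and $a=\xi_j\partial_im$.
\end{itemize}
Indeed, by Taylor's formula, \eqref{ibp}, \eqref{symb} and Proposition \ref{ampl}, the errors in $(R_1)$ and $(R_2)$ are at most $C\e^{2-1/10}\|\dw\|_{\mu_0}(\|w'\|+\|\dw\|)$. The error in $(R_3)$ is at most $C\e^{3-1/10}\|w'\|_{\mu_1}\|w'\|$. By \eqref{sizes}, both are $O(\e^{2/5}\Rm)$.

For instance, \eqref{time} and $(R_3)$ give
\begin{equation}\label{time2}
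\En_{k+1}-\En'\approx h[2\lambda\psi_t,1-m](w',w').
\end{equation}
We denote by $\mathrm{Err}$ any quantity of the form $C\lambda^{-2}\D(\dw)+Ch(\Pe(w)+\Pe(w'))+C$.

\medskip\noindent
4. \emph{The energy balance.} Let $v=K_h*\chi_{E_k}$ and $\tilde v=\tilde K*\chi$. Expanding the quadratic form gives
\begin{equation}\label{bal}
\begin{split}
\En'-\En_k={}&\int\omega^2(\chi'-\chi)(1-2\tilde v)\\
&+[A-A^T,m](\dw,w')-\tfrac12[A+A^T,m](\dw,\dw).
\end{split}
\end{equation}
On $U'=\{x\in U\ ;\ \dist(x,\partial U)>\delta/2\}$ we have $v-\tilde v=((1-\eta)K_h)*\chi_{E_k}$. By \eqref{tail},
\begin{equation}\label{far}
|v-\tilde v|+|\nabla(v-\tilde v)|\le Ch\quad\text{on }U'.
\end{equation}
By \eqref{bdry},
\begin{equation}\label{layer}
\omega^2\chi\le2,\quad\omega^2\chi'\le2\qquad\text{where }\dist(x,\partial U)\le\delta .
\end{equation}
The definition of a discrete flow implies $(\chi'-\chi)(1-2v)\le0$. The integral in \eqref{bal} is therefore at most $Ch\|\dw\|^2+C$, which is at most $\mathrm{Err}$ by \eqref{dw}.

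Let $\theta=\lambda\nabla\psi$. We have $A-A^T=\sum_j(x_j-y_j)b_j$ with $\bar b_j=2\theta_j$, while $\frac12(A+A^T)-1$ vanishes to second order on the diagonal. By \eqref{ibp}, $(R_1)$ and $(R_2)$,
\begin{equation}\label{bal2}
\En'-\En_k\le-\D(\dw)+2i\e\sum_j[\theta_j,\partial_jm](\dw,w')+\mathrm{Err}.
\end{equation}

\medskip\noindent
5. \emph{An inner variation.} Let $Y=4\lambda Sn$ on $\overline V$, extended to $\R^d$ by means of a fixed cutoff. Set
\begin{gather*}
X=\omega^2Y,\qquad M_{ij}=\omega^{-2}\partial_iX_j=2\theta_iY_j+\partial_iY_j,\\
J=h\int\chi'\,\dive\big(X(\tilde v-\tfrac12)\big)\,dx.
\end{gather*}
Choose $\vartheta\in C_c^\infty(U')$, equal to $1$ at the points of $U$ with $\dist(x,\partial U)\ge\delta$. The function $v$ is $C^1$, and $\nabla v=0$ a.e.\ on $\{v=\frac12\}$. Hence
\[
\int\chi'\dive\big(\vartheta X(v-\tfrac12)\big)=\int\dive\big(\vartheta X(v-\tfrac12)_+\big)=0 .
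\]
It follows that
\[
J=h\int\chi'\dive\big((1-\vartheta)X(\tilde v-\tfrac12)\big)+h\int\chi'\dive\big(\vartheta X(\tilde v-v)\big).
\]
The first term is $O(\lambda^2\e)$, by \eqref{layer} and the bounds $|\tilde v|+\e|\nabla\tilde v|\le C$. The second is $O(\lambda^2h^2\|w'\|^2)$, by \eqref{far}. Thus $|J|\le\mathrm{Err}$.

We now compute $J$ in another way. Let $A_1=Y(x)\cdot\nabla\eta(x-y)\,\omega(x)/\omega(y)$, which vanishes near the diagonal. Then
\[
J=-\tfrac h2[\tr M,1](w',w')+h[(\tr M)A+A_1,m](w',w)+i\e\sum_j[Y_jA,\xi_jm](w',w).
\]
Substitute $w=w'-\dw$. By $(R_1)$ and $(R_3)$, the middle term is $\approx h[\tr M,m](w',w')$. Since $\xi_jm$ is odd, $(R_2)$ gives
\[
-i\e[Y_jA,\xi_jm](w',\dw)\approx i\e[Y_j,\xi_jm](\dw,w').
\]
For the same reason, in $[Y_jA,\xi_jm](w',w')$ we may replace $Y_jA$ by its antisymmetric part
\[
\eta(x-y)\frac{X_j(x)-X_j(y)}{2\,\omega(x)\omega(y)}=\frac12\sum_i(x_i-y_i)b_{ij},\qquad\bar b_{ij}=M_{ij}.
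\]
By \eqref{ibp} and $(R_3)$,
\[
i\e\sum_j[Y_jA,\xi_jm](w',w')\approx-\frac h2\sum_{i,j}[M_{ij},\delta_{ij}m+\xi_j\partial_im](w',w').
\]
Altogether,
\begin{equation}\label{J}
\begin{split}
J\approx{}& i\e\sum_j[Y_j,\xi_jm](\dw,w')-\frac h2[\tr M,1-m](w',w')\\
&-\frac h2\sum_{i,j}[M_{ij},\xi_j\partial_im](w',w').
\end{split}
\end{equation}

\medskip\noindent
6. \emph{Freezing the coefficients.} Let $\ell=\lambda^{-4}$, let $\zeta\in C_c^\infty(B(0,1))$ be real with $\int\zeta^2=1$, and set
\[
\zeta_y=\ell^{-d/2}\zeta\big((\cdot-y)/\ell\big),\qquad Z_y=\zeta_y\dw,\qquad W_y=\zeta_yw'.
\]
The functions $Z_y$ and $W_y$ vanish unless $y\in V$. For a coefficient $c$,
\[
\int c(y)\Scal{\zeta_yf}{a(\e D)\zeta_yf'}\,dy=[b_c,a](f,f'),\qquad b_c(x,x')=\int c(y)\zeta_y(x)\zeta_y(x')\,dy .
\]
The amplitude $b_1-1$ is tame and vanishes to second order on the diagonal. By $(R_1)$ and \eqref{cmp},
\begin{equation}\label{loc}
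\int\D(Z_y)\,dy\approx\D(\dw),\qquad\int\Pe(W_y)\,dy\le2\Pe(w').
\end{equation}
Now let $c$ be one of the coefficients in \eqref{time2}, \eqref{bal2} or \eqref{J}. All its derivatives are $O(\lambda^2)$. Thus $b_c$ is tame and $\|\bar b_c-c\|_{C^{2d+3}}\le C\ell\lambda^2=C\lambda^{-2}$. In each of these terms, replacing $c$ by $\bar b_c$ costs at most
\[
C\lambda^{-2}\big(\e\|\dw\|_{\mu_0}\|w'\|_{\mu_1}+h\|w'\|_{\mu_1}^2\big)\le C\lambda^{-2}\Rm,
\]
by \eqref{symb} and Proposition \ref{ampl}. By $(R_2)$ and $(R_3)$, we may then replace $\bar b_c$ by $b_c$.

We add \eqref{time2}, \eqref{bal2} and \eqref{J}, and use $|J|\le\mathrm{Err}$ and \eqref{loc}. With $\kappa=C\lambda^{-2}$, the result is
\begin{equation}\label{frozen}
\En_{k+1}-\En_k\le\int_VQ_y\,dy+Ch\big(\Pe(w)+\Pe(w')\big)+C,
\end{equation}
where
\begin{align*}
Q_y&=-(1-\kappa)\D(Z_y)+\e\Scal{Z_y}{iq_1(y,\e D)W_y}+h\Scal{W_y}{q_2(y,\e D)W_y},\\
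q_1&=(Y\cdot\xi)\,m+2\theta\cdot\nabla m,\\
q_2&=\big(2\lambda\psi_t-\tfrac12\tr M\big)(1-m)-\tfrac12\sum_{i,j}M_{ij}\xi_j\partial_im ,
\end{align*}
and all coefficients are evaluated at $y$.

\medskip\noindent
7. \emph{The sign of the symbol.} We use the notation of Proposition \ref{symbol} with $p=\nabla\psi(y)$. Since $\nabla m=-2\sigma m\nabla\sigma$,
\[
Y\cdot\xi=4\lambda S\alpha\,\sigma(\xi),\qquad\theta\cdot\nabla m=-2\lambda S\beta\,\sigma(\xi)m,\qquad q_1=4\lambda S(\alpha-\beta)\sigma(\xi)m .
\]
Moreover,
\begin{align*}
\tfrac12\tr M&=4\lambda^2S^2+2\lambda(S\dive n+n\cdot\nabla S),\\
-\tfrac12\sum_{i,j}M_{ij}\xi_j\partial_im&=8\lambda^2S^2\alpha\beta\,sm+4\lambda\,sm\,\nabla\sigma(\xi)\cdot\nabla_y(S\alpha).
\end{align*}
Note that $sm\le1-m$, so that $q_1^2/m\le C\lambda^2(1-m)$. Young's inequality in Fourier variables eliminates $Z_y$:
\[
Q_y\le h\Scal{W_y}{q(y,\e D)W_y}+Ch\Pe(W_y),\qquad q=q_2+\frac{q_1^2}{4m}.
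\]
The terms of order $\lambda^2$ in $q$ add up to $4\lambda^2S^2\big((\alpha^2+\beta^2)sm-(1-m)\big)$. Using $1-m=H+(1+\alpha^2)sm$, we find
\[
q=-\Lambda H-4\lambda^2S^2(1-\beta^2)sm+2\lambda(\psi_t-S\dive n)(1-m)+2\lambda\Gamma\,sm,
\]
with
\[
\Lambda=4\lambda^2S^2+2\lambda\,n\cdot\nabla S,\qquad
\Gamma=2\nabla\sigma(\xi)\cdot\nabla_y(S\alpha)-(1+\alpha^2)\,n\cdot\nabla S .
\]
For $h$ small, $0\le\Lambda\le C\lambda^2$.

The function $\Gamma$ is continuous, $0$-homogeneous in $\xi$, and independent of $h$ as a function of $(y,t,\xi)$. It vanishes where $\beta=\pm1$. Indeed, at such a point $\nabla\sigma(\xi)=\pm n$, and $\alpha=\pm1$ is an extreme value of $y\mapsto\alpha$, so that $\nabla_y\alpha=0$. By compactness of $\overline V\times[t_0,t_1]\times\mathbb S^{d-1}$,
\[
\Gamma\le c_0+C(1-\beta^2).
\]
For $\lambda$ large, \eqref{strict} and \eqref{H} now give $q\le-\Lambda H\le-\Lambda L(n\cdot\xi)$. Therefore
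\begin{equation}\label{Qy}
Q_y\le-h\Lambda(y)\Scal{W_y}{L(\e n(y)\cdot D)W_y}+Ch\Pe(W_y).
\end{equation}

\medskip\noindent
8. \emph{Positivity along lines.} We apply Proposition \ref{lines} to $W_y=\gamma_y\chi'$, with $\gamma_y=\zeta_y\omega$ and direction $n(y)$. Let $I_y$ be the corresponding quantity $I$. We have
\[
|\gamma_y(x+z)-\gamma_y(x)|\le C\ell^{-1-d/2}\,|z|\,e^{C\lambda|z|}\,\omega(x),
\]
and the left-hand side vanishes unless $|x-y|\le\ell+|z|$. Taking $z=\e tn(y)$ and integrating first in $y$, we get
\[
\int_VI_y^2\,dy\le Ch\ell^{-2}\|w'\|^2\le C\e\ell^{-2}\Pe(w').
\]
Together with \eqref{Qy} and \eqref{loc}, this yields
\[
\int_VQ_y\,dy\le Ch\big(\lambda^2\e^{1/2}\ell^{-1}+\lambda^2\e\ell^{-2}+1\big)\Pe(w')\le Ch\Pe(w').
\]
Now \eqref{gronwall} follows from \eqref{frozen} and \eqref{equiv}.

\medskip\noindent
9. \emph{Conclusion.} By \eqref{bdry}, $\En_{k_0}\le C$. The energies are nonnegative by \eqref{equiv}, and iterating \eqref{gronwall} gives $\En_k\le C/h$ for $k_0\le k\le k_1$. By \eqref{poinc} and \eqref{equiv}, $\int\omega_k^2\chi_k\le C\e^{-3}$ for $k_0\le k<k_1$. Where $\psi(\cdot,kh)>\delta/2$, we have $\omega_k^2\ge\e^{-d-4}$. Hence
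\[
\big|E_k\cap U\cap\{\psi(\cdot,kh)>\delta/2\}\big|\le C\e^{d+1}.
\]
Let $x\in U$ satisfy $\dist(x,\partial U)>\delta$ and $\psi(x,(k+1)h)>\delta$. A ball of fixed radius around $x$ lies in $U\cap\{\psi(\cdot,kh)>\delta/2\}$. By Proposition \ref{decay},
\[
|K_h*\chi_{E_k}(x)|\le C\e^{-d}\e^{d+1}+Ch<\tfrac12,
\]
so $x\notin E_{k+1}$. The remaining points, and the step $k_0$, are covered by \eqref{bdry}.
\end{proof}

\subsection{The convergence proof}

We first show that a discrete flow cannot enter an empty ball too quickly.

\begin{lemma}\label{ball}
There exists $c_1>0$ such that the following holds for every $\rho>0$ and every $h\le h_0(\rho)$. If a discrete flow satisfies $E_{k_0}\cap B(x_0,\rho)=\emptyset$, then
\[
E_k\cap B(x_0,\rho/2)=\emptyset\qquad\text{whenever }0\le(k-k_0)h\le c_1\rho^2 .
\]
\end{lemma}

\begin{proof}
By translation and parabolic scaling, we may take $x_0=0$, $k_0=0$ and $\rho=1$. Let
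\[
U=\{1/4<|x|<2\},\qquad\delta=1/8,\qquad\psi=1-|x|^2-t/(2c_1).
\]
For $c_1$ small, $\psi$ satisfies the assumptions of Proposition \ref{mp} on $\overline U\times[0,c_1]$.

Suppose that $E_0,\dots,E_k$ do not meet $B(0,1/2)$, and that $(k+1)h\le c_1$. By \eqref{tail}, $E_{k+1}$ does not meet $\overline B(0,3/8)$. So \eqref{bdry} holds for the steps $0,\dots,k+1$. Proposition \ref{mp} shows that $|x|^2\ge1-\frac12-\frac18>\frac14$ on $E_{k+1}\cap U$. The lemma follows by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We use half-relaxed limits, as in \cite{BS}, with Proposition \ref{mp} in place of monotonicity.

\medskip\noindent
1. We prove \eqref{outer} for all discrete flows. Applying it to the complements, with $-g$ and $-u$, then gives \eqref{inner}.

Suppose that \eqref{outer} fails. Then there are $h_j\to0$, discrete flows $(E^j_k)_{k\ge0}$, levels $c_j$, times $k_jh_j\le T$ and points $x_j\in E^j_{k_j}$ such that
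\[
E_0^j\subset\{g\ge c_j\},\qquad u(x_j,k_jh_j)\le c_j-\delta.
\]
The $c_j$ are bounded, because $u$ is bounded and $E^j_0\neq\emptyset$. By $(V_1)$ and the Arzel\`a-Ascoli theorem, we may assume that $c_j\to\bar c$, that $k_jh_j\to\bar t$, and that $u(x_j+\cdot,\cdot)$ converges locally uniformly on $\R^d\times[0,T+1]$ to a bounded uniformly continuous solution $\bar u$.

Let $\Sigma_j=\{(x-x_j,kh_j)\ ;\ k\ge0,\ x\in E^j_k\}$, and let $\Sigma$ be the closed set of all cluster points of sequences $z_j\in\Sigma_j$. A compact set that does not meet $\Sigma$ has a neighborhood that does not meet $\Sigma_j$ for $j$ large. By construction,
\begin{equation}\label{contra}
(0,\bar t)\in\Sigma,\qquad\bar u(0,\bar t)\le\bar c-\delta .
\end{equation}

\medskip\noindent
2. If $\bar u(x,0)<\bar c$, then a fixed ball around $x$ does not meet $E_0^j-x_j$ for $j$ large. By Lemma \ref{ball}, $(x,0)\notin\Sigma$.

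\medskip\noindent
3. We show that $\chi_\Sigma$ is a subsolution, using $(V_3)$. Let $\chi_\Sigma-\varphi$ have a local maximum at $(x_0,t_0)$, with $t_0>0$ and $\varphi(x_0,t_0)=0$. If $(x_0,t_0)\notin\Sigma$, then $\varphi$ has a local minimum there, so that $\nabla\varphi=0$ and $\varphi_t=0$, as required. Otherwise, $\varphi\ge0$ on $\Sigma$ near $(x_0,t_0)$.

Assume first that $\nabla\varphi\ne0$ and $\varphi_t>F(\nabla^2\varphi,\nabla\varphi)$ at $(x_0,t_0)$. Let
\[
\psi=-\varphi-|x-x_0|^4-(t-t_0)^2.
\]
Since $F(-X,-p)=-F(X,p)$, the function $\psi$ satisfies the assumptions of Proposition \ref{mp} on a small cylinder $\overline B(x_0,\rho)\times[t_0-\rho,t_0+\rho]$, in which $\varphi\ge0$ on $\Sigma$. Let $\mathcal C$ be the compact part of this cylinder where $|x-x_0|\ge\rho/2$ or $t\le t_0-\rho/2$. For some $0<\delta'\le\rho/2$, we have $\psi\le-3\delta'$ on $\Sigma\cap\mathcal C$. Hence $\psi+2\delta'\le0$ on $\Sigma_j\cap\mathcal C$ for $j$ large. Proposition \ref{mp}, applied to $\psi+2\delta'$ with the parameter $\delta'$, shows that $\psi\le-\delta'$ on $\Sigma_j$ inside the cylinder. This is impossible, because $(x_0,t_0)\in\Sigma$ and $\psi(x_0,t_0)=0$.

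Assume next that $\nabla\varphi=0$, $\nabla^2\varphi=0$ and $\varphi_t>0$ at $(x_0,t_0)$. For small $\tau>0$, let $\rho=\sqrt{2\tau/c_1}$. On $\overline B(x_0,\rho)\times\{t_0-\tau\}$ we have $\varphi=-\tau\varphi_t(x_0,t_0)+o(\tau)<0$, so this set does not meet $\Sigma$. By Lemma \ref{ball}, for $j$ large, $\Sigma_j$ does not meet $B(x_0,\rho/2)\times[t_0-\tau,t_0+\tau/2]$. Again this contradicts $(x_0,t_0)\in\Sigma$.

\medskip\noindent
4. Let $\Theta$ be continuous and nondecreasing, equal to $0$ on $(-\infty,\bar c-\delta]$ and to $1$ on $[\bar c,\infty)$. By step 2, $\chi_\Sigma\le\Theta(\bar u)$ at $t=0$. By step 3, $(V_1)$ and $(V_2)$, this inequality holds on $\R^d\times[0,T+1)$. At $(0,\bar t)$, it contradicts \eqref{contra}.
\end{proof}

\subsection{Discussion}

The consistency result of \cite{BBC} is stated for the operators
\[
G_h^+\varphi=\sup\{c\ ;\ K_h*\chi_{\{\varphi\ge c\}}\ge\tfrac12\},\qquad
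G_h^-\varphi=\inf\{c\ ;\ K_h*\chi_{\{\varphi\ge c\}}<\tfrac12\},
\]
which may differ because $T_h$ does not preserve inclusions. Theorem \ref{main} shows that the difference disappears once the datum is rounded. Let $g_\delta=\delta[g/\delta]$, and let $h$ be so small that the theorem holds with $\delta/2$. For $kh\le T$ and $j\in\mathbb Z$,
\[
T_h^k\{g\ge(j+1)\delta\}\subset\{u(\cdot,kh)>(j+\tfrac12)\delta\}\subset T_h^k\{g\ge j\delta\}.
\]
The level sets thus remain nested. By induction on $k$, both $(G_h^+)^kg_\delta(x)$ and $(G_h^-)^kg_\delta(x)$ equal $\delta\max\{j\ ;\ x\in T_h^k\{g\ge j\delta\}\}$, and
\[
\big\|(G_h^\pm)^kg_\delta-u(\cdot,kh)\big\|_{L^\infty}\le\tfrac32\,\delta .
\]
We do not know whether the rounding can be omitted for these operators.

Our theorem concerns the scheme \eqref{Th}, with threshold $1/2$. The consistency result of \cite{BBC} also allows a threshold $\frac12+c\sqrt h$, which models a forcing term. We have not treated that case, nor the phase-field variant used in their simulations, and we give no rate of convergence. Finally, the smoothness of $\phi^o$ is used in the tail bound \eqref{tail}, in the symbol bounds \eqref{symb} and in the choice of the field $Y$. Convergence for nonsmooth anisotropies, in particular crystalline ones, remains open.

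\begin{thebibliography}{99}
\small
\bibitem{BG} G. Barles and C. Georgelin. A simple proof of convergence for an approximation scheme for computing motions by mean curvature. \emph{SIAM J. Numer. Anal.} 32 (1995), 484--500.
\bibitem{BSS} G. Barles, H. M. Soner and P. E. Souganidis. Front propagation and phase field theory. \emph{SIAM J. Control Optim.} 31 (1993), 439--469.
\bibitem{BS} G. Barles and P. E. Souganidis. Convergence of approximation schemes for fully nonlinear second order equations. \emph{Asymptotic Anal.} 4 (1991), 271--283.
\bibitem{BBC} E. Bonnetier, E. Bretin and A. Chambolle. Consistency result for a non monotone scheme for anisotropic mean curvature flow. \emph{Interfaces Free Bound.} 14 (2012), 1--35. arXiv:1005.4794.
\bibitem{Br} K. A. Brakke. \emph{The motion of a surface by its mean curvature.} Princeton University Press, 1978.
\bibitem{CN} A. Chambolle and M. Novaga. Convergence of an algorithm for the anisotropic and crystalline mean curvature flow. \emph{SIAM J. Math. Anal.} 37 (2006), 1978--1987.
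\bibitem{CGG} Y.-G. Chen, Y. Giga and S. Goto. Uniqueness and existence of viscosity solutions of generalized mean curvature flow equations. \emph{J. Differential Geom.} 33 (1991), 749--786.
\bibitem{EE} M. Elsey and S. Esedo\u glu. Threshold dynamics for anisotropic surface energies. \emph{Math. Comp.} 87 (2018), 1721--1756.
\bibitem{EJ} S. Esedo\u glu and M. Jacobs. Convolution kernels and stability of threshold dynamics methods. \emph{SIAM J. Numer. Anal.} 55 (2017), 2123--2150.
\bibitem{EJZ} S. Esedo\u glu, M. Jacobs and P. Zhang. Kernels with prescribed surface tension \& mobility for threshold dynamics schemes. \emph{J. Comput. Phys.} 337 (2017), 62--83.
\bibitem{EO} S. Esedo\u glu and F. Otto. Threshold dynamics for networks with arbitrary surface tensions. \emph{Comm. Pure Appl. Math.} 68 (2015), 808--864.
\bibitem{Ev} L. C. Evans. Convergence of an algorithm for mean curvature motion. \emph{Indiana Univ. Math. J.} 42 (1993), 533--557.
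\bibitem{ES} L. C. Evans and J. Spruck. Motion of level sets by mean curvature I. \emph{J. Differential Geom.} 33 (1991), 635--681.
\bibitem{FL} J. Fuchs and T. Laux. Strong convergence of the thresholding scheme for the mean curvature flow of mean convex sets. arXiv:2201.00413.
\bibitem{Giga} Y. Giga. \emph{Surface evolution equations. A level set approach.} Birkh\"auser, 2006.
\bibitem{GGIS} Y. Giga, S. Goto, H. Ishii and M.-H. Sato. Comparison principle and convexity preserving properties for singular degenerate parabolic equations on unbounded domains. \emph{Indiana Univ. Math. J.} 40 (1991), 443--470.
\bibitem{Il1} T. Ilmanen. Convergence of the Allen-Cahn equation to Brakke's motion by mean curvature. \emph{J. Differential Geom.} 38 (1993), 417--461.
\bibitem{Il2} T. Ilmanen. Elliptic regularization and partial regularity for motion by mean curvature. \emph{Mem. Amer. Math. Soc.} 108 (1994), no. 520.
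\bibitem{IPS} H. Ishii, G. E. Pires and P. E. Souganidis. Threshold dynamics type approximation schemes for propagating fronts. \emph{J. Math. Soc. Japan} 51 (1999), 267--308.
\bibitem{LO1} T. Laux and F. Otto. Convergence of the thresholding scheme for multi-phase mean-curvature flow. \emph{Calc. Var. Partial Differential Equations} 55 (2016). arXiv:1602.05857.
\bibitem{LO2} T. Laux and F. Otto. Brakke's inequality for the thresholding scheme. \emph{Calc. Var. Partial Differential Equations} 59 (2020). arXiv:1708.03071.
\bibitem{LSU} T. Laux, K. Stinson and C. Ullrich. Diffuse-interface approximation and weak-strong uniqueness of anisotropic mean curvature flow. \emph{European J. Appl. Math.} 36 (2025).
\bibitem{MBO} B. Merriman, J. Bence and S. Osher. Diffusion generated motion by mean curvature. In \emph{Computational Crystal Growers Workshop}, Amer. Math. Soc., 1992.
\bibitem{SY} D. Swartz and N. K. Yip. Convergence of diffusion generated motion to motion by mean curvature. \emph{Comm. Partial Differential Equations} 42 (2017). arXiv:1703.06519.
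\end{thebibliography}

\end{document}
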